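\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=cyan,citecolor=magenta]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\car}{\operatorname{car}}

\title{Acyclic maps, special cube complexes, and the homology of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing

\begin{abstract}
We prove a Kan--Thurston theorem for linear groups: every connected complex of dimension at most $d$ is a plus construction on a linear group whose degree $N$ depends only on $d$, and this group can be found in $\mathsf{SL}_N(\mathbb{Z})$ if the complex is countable. The same construction shows that every connected complex, of any dimension, has the homology of a residually finite group.
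\end{abstract}

\maketitle

\section{Introduction}

A map $Y\rightarrow X$ of connected CW complexes is \emph{acyclic} if it induces an isomorphism on homology for every system of local coefficients on $X$. Equivalently, its homotopy fiber has the integral homology of a point; in this case $X$ is, up to homotopy, a plus construction on $Y$ \cite{HH}. The aim of this paper is to determine which spaces receive an acyclic map from the classifying space $B\Gamma$ of a torsion-free group $\Gamma$ of integer matrices.

If no condition is placed on $\Gamma$, then every connected complex does, by the theorem of Kan and Thurston \cite{KT}. Much subsequent work has been concerned with how well behaved $\Gamma$ can be. For a finite complex $X$, Baumslag--Dyer--Heller \cite{BDH} showed that $B\Gamma$ can be taken finite (see also Maunder \cite{Maunder}), Hausmann \cite{Hausmann} that $\Gamma$ can be taken to be a duality group, and Leary \cite{Leary} that $B\Gamma$ can be taken to be a compact nonpositively curved cube complex. Kim \cite{Kim} obtained the last two properties simultaneously. None of these properties implies that $\Gamma$ has a nontrivial finite quotient; see for instance \cite{BM}. Within the class of residually finite groups, Bridson \cite{Bridson} showed that every recursively presented abelian group is the second homology of a finitely generated group. To our knowledge, it has remained open whether the Kan--Thurston theorem holds with $\Gamma$ linear, or even residually finite, already for finite complexes. Our main result settles this, with a bound on the size of the matrices that depends only on the dimension.

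\begin{theorem}\label{linear}
For every $d\geq 0$ there is an integer $N=N(d)$ with the following property. If $X$ is a connected CW complex of dimension at most $d$, then there are a group $\Gamma$, a model for $B\Gamma$ of dimension at most $d$, and an acyclic map $B\Gamma\rightarrow X$, such that
\begin{enumerate}
\item\label{linear-1} $\Gamma$ embeds in $\mathsf{SL}_N(\mathsf{R})$ for some integral domain $\mathsf{R}$ of characteristic zero;
\item\label{linear-2} if $X$ is countable, then $\Gamma$ embeds in $\mathsf{SL}_N(\mathbb{Z})$;
\item\label{linear-3} if $X$ is finite, then $B\Gamma$ is a compact virtually special cube complex.
\end{enumerate}
\end{theorem}

Thus, for example, given arbitrary countable abelian groups $M_1,\ldots,M_{d-1}$, one may take $X$ to be a wedge of Moore spaces and obtain a torsion-free subgroup $\Gamma<\mathsf{SL}_{N(d)}(\mathbb{Z})$ with $H_i(\Gamma;\mathbb{Z})\cong M_i$ for $1\leq i\leq d-1$ and no homology in higher degrees. Likewise, the cohomology ring of any finite connected complex, together with its Steenrod operations, is that of a group of integer matrices with a finite classifying space.

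The dependence of $N$ on $d$ cannot be removed from (\ref{linear-2}). Indeed, a torsion-free subgroup of $\mathsf{SL}_N(\mathbb{Z})$ acts freely and properly on a contractible manifold of dimension less than $N^2$, so the case $X=S^d$ forces $N^2>d$. For the same reason, the hypotheses of (\ref{linear-2}) are necessary, and we obtain the following characterization.

\begin{corollary}\label{characterization}
A connected CW complex receives an acyclic map from the classifying space of a torsion-free subgroup of some $\mathsf{GL}_n(\mathbb{Z})$ if and only if it is homotopy equivalent to a countable finite-dimensional complex.
\end{corollary}

On the other hand, if one asks only for residual finiteness, then no hypothesis on $X$ is needed.

\begin{theorem}\label{rf}
For every connected CW complex $X$, there are a torsion-free residually finite group $\Gamma$ and an acyclic map $B\Gamma\rightarrow X$. Moreover, $\Gamma$ can be chosen so that each of its finitely generated subgroups is linear over $\mathbb{Z}$.
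\end{theorem}

Applied to aspherical complexes, these theorems yield a counterpart to the Rips construction \cite{Rips} in which the kernel is acyclic rather than finitely generated.

\begin{corollary}\label{rips}
Every group $Q$ fits into an exact sequence $1\rightarrow \Lambda\rightarrow\Gamma\rightarrow Q\rightarrow 1$ with $\Gamma$ residually finite and $\Lambda$ acyclic. If $Q$ has a countable classifying space of dimension $d$, then one can take $\Gamma<\mathsf{SL}_{N(d)}(\mathbb{Z})$. If this classifying space is finite, then one can in addition take $\Gamma$ to be the fundamental group of a compact virtually special cube complex.
\end{corollary}

The inductive scheme we follow goes back to \cite{KT,BDH,Maunder}, and was carried out with cube complexes in \cite{Leary}: one replaces the simplices of $X$ with acyclic spaces, and at each stage embeds the result in an acyclic space by attaching products with a fixed acyclic complex $A$. What we add is, first, that for a suitable $A$ the ambient acyclic spaces can be kept virtually special, and arranged to retract onto one another; and second, that all the groups arising from countable complexes of a given dimension embed in the fundamental group of a single compact virtually special complex. The one deep ingredient is Agol's theorem \cite{Agol}, which is applied only to $A$.

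\subsection*{Organization of the paper}
In Section~\ref{gluing}, we show that virtual specialness survives the gluing operation from which all our complexes are built (Theorem~\ref{main}). Section~\ref{replacing} contains the construction of the groups and the proof of Theorem~\ref{rf}. In Section~\ref{degree}, we bound the degree, and prove Theorem~\ref{linear} and the two corollaries.

\section{Gluing products along local isometries}\label{gluing}

We begin by fixing terminology; see \cite{HW} for background. Cube complexes are allowed to be disconnected, and their cubes need not be embedded. A cube complex is \emph{nonpositively curved} if the link of each vertex is a flag simplicial complex. A combinatorial map $f:Y\rightarrow X$ to a nonpositively curved cube complex is a \emph{local isometry} if it embeds $\lk_Y(y)$ as a full subcomplex of $\lk_X(f(y))$ for each vertex $y$; in this case $Y$ is also nonpositively curved. A subcomplex is \emph{locally convex} if its inclusion is a local isometry. Connected, locally finite, nonpositively curved cube complexes are aspherical, and local isometries between them are $\pi_1$-injective \cite[Ch.~II.4, II.5]{BH}.

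We call a compact nonpositively curved cube complex $X$ \emph{special} if it admits a local isometry to the Salvetti complex of a right-angled Artin group. If the latter is defined by the finite simplicial graph $\mathcal{G}$, then such a map amounts to orienting the edges of $X$ and labeling them with vertices of $\mathcal{G}$ in such a way that
\begin{enumerate}
\item[(S1)] opposite sides of a square have the same label and the same direction;
\item[(S2)] at each vertex, at most one incoming and at most one outgoing edge carry any given label;
\item[(S3)] two germs of edges at a vertex span a corner of a square if and only if their labels are adjacent in $\mathcal{G}$.
\end{enumerate}
We call $X$ \emph{virtually special} if it has a special finite cover. This agrees with the usual definition by \cite[Prop.~3.10, Thm.~4.2]{HW}. By pulling back finite covers, one sees that a compact complex with a local isometry to a virtually special complex is virtually special. Right-angled Artin groups are linear over $\mathbb{Z}$ \cite{HsuWise,DJ2}, and hence, by inducing representations, so is the fundamental group of any connected virtually special complex. Two edges are \emph{parallel} if they are equivalent under the relation generated by being opposite sides of a square.

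Now let $f:Y\rightarrow X$ be a local isometry, and let $B$ be a nonpositively curved cube complex with a distinguished vertex $b$. We write
\[
X\cup_f(Y\times B)
\]
for the cube complex obtained from $X\sqcup(Y\times B)$ by identifying $(y,b)$ with $f(y)$ for all $y\in Y$. The link in this complex of a vertex $x\in X$ is
\begin{equation}\label{link}
\lk_X(x)\ \cup\bigcup_{y\in f^{-1}(x)}\lk_Y(y)\ast L_y,
\end{equation}
where the $L_y$ are disjoint copies of $\lk_B(b)$, and $\lk_Y(y)$ is viewed as a full subcomplex of $\lk_X(x)$. A set of pairwise adjacent vertices of \eqref{link} meets at most one $L_y$, and if it meets $L_y$, then its remaining vertices lie in $\lk_Y(y)$. Thus \eqref{link} is flag. All other links are links in $Y\times B$, so that $X\cup_f(Y\times B)$ is nonpositively curved.

\begin{theorem}\label{main}
Let $f:Y\rightarrow X$ be a local isometry of compact cube complexes, and let $B$ be a compact cube complex with a distinguished vertex $b$. If $X$ and $B$ are virtually special, then so is $X\cup_f(Y\times B)$.
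\end{theorem}

Related combination theorems are due to Huang--Wise \cite{HuangWise} and, for doubles, to Li \cite{Li}. We will deduce Theorem~\ref{main} from the following lemma, which is a form of the canonical completion of Haglund--Wise \cite[\S6]{HW}; statements of this kind also appear in work of Shepherd \cite{Shepherd}. We give a direct proof.

\begin{lemma}\label{completion}
Let $f:Y\rightarrow X$ be a local isometry of compact cube complexes, with $X$ special. Then there is a finite cover $\hat X\rightarrow X$ such that the fiber product $\hat Y=Y\times_X\hat X$ is a disjoint union of subcomplexes $Y_j$, each of which satisfies the following:
\begin{enumerate}
\item\label{completion-1} $Y_j$ embeds in $\hat X$;
\item\label{completion-2} if an edge of $\hat X$ has an endpoint in $Y_j$ and is parallel in $\hat X$ to an edge of $Y_j$, then it lies in $Y_j$.
\end{enumerate}
\end{lemma}

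\begin{proof}
Fix a labeling of $X$ satisfying (S1)--(S3) and pull it back to $Y$, where it satisfies the same conditions. Let $V$ be the vertex set of $Y$. For a label $s$, let $Y(s)$ be the directed graph with vertex set $V$ formed by the $s$-edges of $Y$, and let $D_s\subset V$ be the set of initial vertices of these edges. By (S2), each component of $Y(s)$ is a directed cycle or a directed path, possibly a single vertex. Let $\bar s$ be the permutation of $V$ that moves each vertex one step forward in its component, and returns the last vertex of each path to the first.

We claim that if $s$ and $t$ are adjacent labels, then $\bar s$ preserves $D_t$ and commutes with $\bar t$. Consider a $t$-edge from $u$ to $u'$. By (S3) and (S1), an $s$-edge starts (respectively, ends) at $u$ if and only if one starts (resp., ends) at $u'$, and in that case the other endpoints of the two $s$-edges are again joined by a $t$-edge in the same direction. Following $t$-edges therefore defines an isomorphism from the component of $Y(s)$ containing $u$ to the one containing $u'$. Hence there is a $t$-edge from $\bar s(u)$ to $\bar s(u')$. As $V$ is finite, this shows that $\bar s$ is an automorphism of $Y(t)$, and the claim follows.

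Define $\hat X$ to have vertices $(x,\pi)$, where $x$ is a vertex of $X$ and $\pi\in\mathrm{Sym}(V)$. Each $s$-edge $e$ from $x$ to $x'$ lifts to an edge $(e,\pi)$ from $(x,\pi)$ to $(x',\bar s\pi)$. By the claim, the boundary of each square lifts to closed paths, so this defines a finite cover of $X$. The vertices of $\hat Y$ are the pairs $(y,\pi)\in V\times\mathrm{Sym}(V)$, and its $s$-edges run from $(y,\pi)$ to $(\bar s(y),\bar s\pi)$ for $y\in D_s$. In particular, $\pi^{-1}(y)$ is constant on each component of $\hat Y$. For $v\in V$, let $Y_v$ be the union of the components on which $\pi^{-1}(y)=v$. The map $(y,\pi)\mapsto(f(y),\pi)$ is injective on the vertices of $Y_v$, since there $y=\pi(v)$. Being injective on links, it is an embedding. This proves (\ref{completion-1}).

For (\ref{completion-2}), fix $v$, and say an $s$-edge $(e,\pi)$ of $\hat X$ is \emph{marked} if $\pi(v)\in D_s$. The edges of $Y_v$ are marked. The side opposite to $(e,\pi)$ in a square has the form $(e',\bar t^{\pm1}\pi)$ with $t$ adjacent to $s$, so by the claim an edge parallel to a marked edge is marked. Finally, let $(e,\pi)$ be a marked $s$-edge from $(x,\pi)$ to $(x',\bar s\pi)$ with an endpoint in $Y_v$. Set $y=\pi(v)$, and let $e_Y$ be the $s$-edge of $Y$ from $y$ to $\bar s(y)$. Then $x=f(y)$ or $x'=f(\bar s(y))$, according to which endpoint lies in $Y_v$. In either case $e=f(e_Y)$ by (S2), so that $(e,\pi)$ lies in $Y_v$.
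\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The complex $X\cup_f(Y\times B)$ retracts to $X$ via $(y,\beta)\mapsto f(y)$. Pulling back finite covers of $X$ along this retraction, we may assume that $X$ is special, and then that $Y$ is a disjoint union of complexes $Y_j$ satisfying the conclusions of Lemma~\ref{completion} in $X$.

Keeping the orientations given by a special labeling of $X$, relabel each edge of $X$ by its parallelism class. Let $\mathcal{G}_X$ be the graph in which two classes are adjacent if they contain consecutive sides of some square. Edges in the same class had the same old label, and edges in adjacent classes had adjacent old labels. It follows that the new labeling again satisfies (S1)--(S3).

Let $\hat B\rightarrow B$ be a special finite cover, with labels in a graph $\mathcal{G}_B$, and let $F\subset\hat B$ be the fiber over $b$. Let $Z$ be the complex obtained from $X\times F$ by attaching each $Y_j\times\hat B$ along $Y_j\times F$. Then $Z$ is a finite cover of $X\cup_f(Y\times B)$. Form a graph $\mathcal{G}$ from the disjoint union of $\mathcal{G}_X$ and one copy $\mathcal{G}_j$ of $\mathcal{G}_B$ for each $j$, by joining every vertex of $\mathcal{G}_j$ to every class that contains an edge of $Y_j$. Each edge of $Z$ is either \emph{horizontal}, meaning that it is a copy of an edge of $X$, or else is a copy of an edge of $\hat B$ within some $Y_j\times\hat B$, in which case we call it \emph{$j$-vertical}. Label and orient the horizontal edges using $\mathcal{G}_X$, and the $j$-vertical edges using $\mathcal{G}_j$.

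Condition (S1) is immediate. Condition (S2) holds because, by Lemma~\ref{completion}(\ref{completion-1}), the $j$-vertical germs at a vertex of $Z$ form at most one copy of the set of germs at a vertex of $\hat B$. For two horizontal germs, (S3) holds because it does in $X$ and in each $Y_j$; for two $j$-vertical germs, because it does in $\hat B$. For $j\neq j'$, a $j$-vertical and a $j'$-vertical germ span no square, and their labels are not adjacent. Lastly, consider a horizontal germ and a $j$-vertical germ at the same vertex. They span a square if and only if the corresponding edge of $X$ lies in $Y_j$. This edge has an endpoint in $Y_j$, so by Lemma~\ref{completion}(\ref{completion-2}) it lies in $Y_j$ if and only if its class contains an edge of $Y_j$, that is, if and only if the two labels are adjacent. Thus $Z$ is special.
\end{proof}

\section{Replacing simplices with acyclic complexes}\label{replacing}

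We first need a single nontrivial acyclic complex to which Theorem~\ref{main} applies. Acyclic nonpositively curved square complexes were constructed by Leary \cite{Leary}; the following example is convenient for us.

\begin{lemma}\label{block}
There are a compact, acyclic, virtually special square complex $A$, a vertex $a\in A$, and a local isometry $\gamma:[0,2]\rightarrow A$ with $\gamma(0)=\gamma(2)=a\neq\gamma(1)$.
\end{lemma}

\begin{proof}
Write $[x,y]=xyx^{-1}y^{-1}$, and let $A$ be the $2$-complex of the presentation
\[
\big\langle\, x_i\ \ (i\in\mathbb{Z}/50)\ \big|\ x_i\,[x_{i+10},x_{i+11}]\,[x_{i+12},x_{i+16}]\ \ (i\in\mathbb{Z}/50)\,\big\rangle ,
\]
with unique vertex $a$. The matrix of exponent sums is the identity, so $A$ is acyclic. Let $x_i^-$ and $x_i^+$ denote the initial and terminal germs of the edge $x_i$. Reading off the nine corners of a relator, one finds that the edges of the link of $a$ are
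\begin{align*}
&\{x_i^+,x_{i+k}^-\}\quad\text{for } k\in\{10,\pm1,\pm4\},\\
&\{x_i^+,x_{i+k}^+\}\quad\text{for } k\in\{1,4\},\\
&\{x_i^-,x_{i+k}^-\}\quad\text{for } k\in\{1,16\},
\end{align*}
each occurring once. A triangle in this graph would give a signed sum of three of the numbers $k$ that vanishes modulo $50$, and hence vanishes, as $3\cdot16<50$. No signed sum of three elements of $\{1,4\}$, or of $\{1,16\}$, is zero, which excludes triangles whose vertices all have the same sign. The differences between distinct elements of $\{10,\pm1,\pm4\}$ have absolute values $2,3,5,6,8,9,11,14$. None of these is $1$, $4$, or $16$, which excludes the remaining triangles. The link thus has girth at least $4$.

Metrizing each $2$-cell as a regular right-angled hyperbolic nonagon makes $A$ locally $\mathrm{CAT}(-1)$, so that $\pi_1(A)$ is Gromov-hyperbolic. Now subdivide each nonagon into nine squares by joining its center to the midpoints of its sides. The link of $a$ is unchanged, the link of a center is a $9$-cycle, and the link of a midpoint is a complete bipartite graph. Hence $A$ becomes a nonpositively curved square complex. By Agol's theorem \cite[Thm.~1.1]{Agol}, a compact nonpositively curved cube complex with hyperbolic fundamental group is virtually special. Take $\gamma$ to be the path traversing the two halves of $x_0$; these halves span no square at their common midpoint.
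\end{proof}

We now associate to each finite simplicial complex $K$ two compact cube complexes $T(K)$ and $U(K)$, and a combinatorial map $g:T(K)\rightarrow U(K)$. The construction is by induction on $\dim K$, and is natural: injective simplicial maps induce combinatorial embeddings that commute with $g$.

If $\dim K\leq0$, let $T(K)=K$ and let $U(K)$ be a point. Suppose that $\dim K=k\geq1$, and let $K'$ be the $(k-1)$-skeleton of $K$. For each $k$-simplex $\sigma$ of $K$, let
\[
C_\sigma=\big(T(\partial\sigma)\times[0,2]\big)\cup U(\partial\sigma),\qquad (y,2)\sim g(y),
\]
be the mapping cylinder of $g:T(\partial\sigma)\rightarrow U(\partial\sigma)$. Let $T(K)$ be obtained from $T(K')$ by attaching each $C_\sigma$ along $T(\partial\sigma)\times\{0\}$. Next, let $S$ be the disjoint union of the complexes $T(\partial\sigma)$ over all $k$-simplices $\sigma$, let $f:S\rightarrow U(K')$ be given by $g$ on each of them, and set
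\[
U(K)=U(K')\cup_f(S\times A),
\]
with $a$ as the distinguished vertex of $A$. Extend $g$ over $C_\sigma$ by sending $(y,t)$ to the point $(y,\gamma(t))$ of $T(\partial\sigma)\times A\subset S\times A$, and by using the inclusion $U(\partial\sigma)\subset U(K')$ on the far end of the cylinder. These prescriptions agree where they overlap, since $\gamma(0)=\gamma(2)=a$.

Each cube $q$ of $T(K)$ or $U(K)$ is added on account of a unique simplex of $K$, which we call its \emph{carrier} and denote by $\car(q)$; the initial point of $U(K)$ has empty carrier. For a subcomplex $L\subset K$, the complexes $T(L)$ and $U(L)$ consist exactly of the cubes whose carriers lie in $L$. We will use the following observation repeatedly.
\begin{itemize}
\item[($\ast$)] At each corner of a positive-dimensional cube $q$ of $T(K)$ or $U(K)$, some edge of $q$ has the same carrier as $q$.
\end{itemize}
Indeed, if $q$ is a product whose factor in $[0,2]$ or in $A$ has positive dimension, one takes an edge in the direction of that factor; in all other cases, every face of $q$ has the same carrier as $q$. It follows from ($\ast$) that a cube lies in $T(L)$ (respectively, in $U(L)$) as soon as all its edges at some corner do.

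\begin{proposition}\label{functor}
Let $K$ be a finite simplicial complex of dimension at most $k$, where $k\geq0$.
\begin{enumerate}
\item\label{functor-1} The complex $U(K)$ is acyclic and virtually special, and $\dim U(K)\leq k+1$.
\item\label{functor-2} The map $g$ is a local isometry, and $\dim T(K)\leq k$. In particular, $T(K)$ is virtually special.
\item\label{functor-3} For each subcomplex $L\subset K$, the subcomplexes $T(L)\subset T(K)$ and $U(L)\subset U(K)$ are locally convex.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction on $k$, the case $k=0$ being trivial. The bounds on dimension are clear from the construction. By induction, $f:S\rightarrow U(K')$ is a local isometry, so $U(K)$ is virtually special by Theorem~\ref{main}. Since $A$ is acyclic, excision and the K\"unneth formula give
\[
H_*\big(U(K),U(K')\big)\cong H_*\big(S\times A,S\times\{a\}\big)=0,
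\]
so that $U(K)$ is acyclic. This proves (\ref{functor-1}).

For (\ref{functor-2}), we compare links using \eqref{link}. There are three kinds of vertices. At a vertex $(y,1)$ of some $C_\sigma$, the map $g$ is locally the product of the identity with $\gamma$, and there is nothing to check.

The link in $T(K)$ of a vertex $y\in T(K')$ is obtained from $\lk_{T(K')}(y)$ by adding one cone over $\lk_{T(\partial\sigma)}(y)$ for each $k$-simplex $\sigma$ with $y\in T(\partial\sigma)$. By induction, $g$ embeds $\lk_{T(K')}(y)$ as a full subcomplex of $\lk_{U(K')}(g(y))$. Distinct $\sigma$ give distinct vertices of $S$, so the cone points are sent into distinct copies of $\lk_A(a)$ in \eqref{link}, and their images are pairwise nonadjacent. The simplices of $\lk_{U(K')}(g(y))$ joined to the image of the cone point for $\sigma$ are exactly those of $g(\lk_{T(\partial\sigma)}(y))$. Hence $g$ embeds the link of $y$ as a full subcomplex.

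Finally, the link of a vertex $u\in U(\partial\sigma)\subset C_\sigma$ is obtained from $\lk_{U(\partial\sigma)}(u)$ by adding one cone over $g(\lk_{T(\partial\sigma)}(y))$ for each $y\in T(\partial\sigma)$ with $g(y)=u$. The complex $U(\partial\sigma)$ is locally convex in $U(K')$ by induction, and the cone points are again sent into distinct copies of $\lk_A(a)$. The same reasoning therefore applies. This proves (\ref{functor-2}), and (\ref{functor-3}) now follows from ($\ast$).
\end{proof}

For an arbitrary simplicial complex $K$, we define $T(K)$, $U(K)$, and $g$ by taking the union over all finite subcomplexes of $K$. The description by skeleta and carriers remains valid.

\begin{lemma}\label{acyclic}
For every simplicial complex $K$, there is a map $T(K)\rightarrow K$ inducing an isomorphism on homology for every system of local coefficients on $K$.
\end{lemma}

\begin{proof}
Since simplices are contractible, we may construct skeleton by skeleton a map sending $T(\sigma)$ into $\sigma$ for each simplex $\sigma$. We show that any such map has the required property. By passing to direct limits, it suffices to treat finite complexes, and we induct on $k=\dim K$, the case $k\leq0$ being clear. Let $\mathcal{M}$ be a local system on $K$, and let $\sigma$ be a $k$-simplex. Then $\mathcal{M}$ is constant on $\sigma$. The complex $T(\sigma)=C_\sigma$ deformation retracts to $U(\partial\sigma)$ and is thus acyclic, so $T(\sigma)\rightarrow\sigma$ is an isomorphism on homology with coefficients in $\mathcal{M}$. So is $T(\partial\sigma)\rightarrow\partial\sigma$, by induction. By the five lemma and excision, the map
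\[
H_*\big(T(K),T(K');\mathcal{M}\big)=\bigoplus_\sigma H_*\big(T(\sigma),T(\partial\sigma);\mathcal{M}\big)\longrightarrow\bigoplus_\sigma H_*(\sigma,\partial\sigma;\mathcal{M})=H_*(K,K';\mathcal{M})
\]
is an isomorphism. The inductive hypothesis for $K'$ and another application of the five lemma complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rf}]
Every CW complex is homotopy equivalent to a simplicial complex \cite[Thm.~2C.5]{Hatcher}, so we may assume that $X$ is a connected simplicial complex $K$. By Lemma~\ref{acyclic}, the complex $T(K)$ is connected and admits an acyclic map to $K$. Set $\Gamma=\pi_1(T(K))$.

The complex $T(K)$ is the directed union of the complexes $T(L)$, where $L$ ranges over the finite connected subcomplexes of $K$ containing a fixed vertex. By Proposition~\ref{functor}, these are compact, aspherical, and virtually special, and the inclusions between them are $\pi_1$-injective. Hence $T(K)$ is a model for $B\Gamma$, and $\Gamma$ is the directed union of the groups $\pi_1(T(L))$, each of which is torsion-free and linear over $\mathbb{Z}$. Similarly, $\pi_1(U(K))$ is the directed union of the groups $\pi_1(U(L))$. Since each $g:T(L)\rightarrow U(L)$ is a local isometry, $\Gamma$ embeds in $\pi_1(U(K))$.

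It remains to show that $\pi_1(U(K))$ is residually finite. For a finite subcomplex $L\subset K$, we define a retraction $r:U(K)\rightarrow U(L)$ by induction over the skeleta of $K$, starting with the identity on the initial point. On the piece $T(\partial\sigma)\times A$, let $r$ be the identity if $\sigma\in L$, and set $r(y,\beta)=r(g(y))$ otherwise. This is compatible with the attaching map, because $g(T(\partial\sigma))\subset U(L)$ when $\sigma\in L$. Any nontrivial element of $\pi_1(U(K))$ lies in some $\pi_1(U(L))$, and is then fixed by the corresponding retraction. As $\pi_1(U(L))$ is linear over $\mathbb{Z}$, the element survives in a finite quotient.
\end{proof}

\section{Bounding the degree}\label{degree}

Fix $d\geq0$, let $I=\{0,\ldots,d\}$, and let $\Delta$ be the simplex with vertex set $I$, whose faces we identify with subsets of $I$. Set $P=T(\Delta)$. Give the circle $S^1=\mathbb{R}/\mathbb{Z}$ its cube structure with one vertex and one edge, and define
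\[
W\subset P\times(S^1)^I
\]
to be the union of the cubes $q\times r$ such that the $i$th coordinate is constant on $r$ for every $i\in\car(q)$. This is a compact connected subcomplex that depends only on $d$.

\begin{lemma}\label{universal}
The complex $W$ is virtually special.
\end{lemma}

\begin{proof}
For $0\leq j\leq d+1$, let $W_j\subset W$ be the union of the cubes $q\times r$ for which the $i$th coordinate is constant on $r$ for all $i\geq j$. Then $W_0=P$ is virtually special by Proposition~\ref{functor}, and $W_{d+1}=W$. Let $j\leq d$, suppose that $W_j$ is virtually special, and let $Y_j\subset W_j$ be the union of the cubes $q\times r$ with $j\notin\car(q)$. By ($\ast$), the subcomplex $Y_j$ is locally convex in $W_j$. Moreover, $W_{j+1}$ is obtained from $W_j$ by attaching $Y_j\times S^1$ along $Y_j$. Thus $W_{j+1}$ is virtually special by Theorem~\ref{main}.
\end{proof}

A \emph{coloring} of a simplicial complex $K$ is a simplicial map $c:K\rightarrow\Delta$ that is injective on each simplex. By naturality, a coloring gives identifications $T(\sigma)\cong T(c(\sigma))\subset P$ that are compatible with passing to faces. In other words, $T(K)$ is assembled from copies of $P$ and its faces as in the construction of Williams \cite{Williams}; compare \cite{DJ1}. The induced map $T(K)\rightarrow P$ folds these copies onto one another, and the purpose of the circles in $W$ is to pull them apart.

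\begin{proposition}\label{embedding}
If $K$ is a countable connected simplicial complex admitting a coloring, then $\pi_1(T(K))$ embeds in $\pi_1(W)$.
\end{proposition}

\begin{proof}
Choose an injection $\nu$ from the vertex set of $K$ to $\mathbb{Z}$. For each nonempty simplex $\sigma$ of $K$, consider the affine subspace
\[
E_\sigma=\big\{p\in\mathbb{R}^I: p_{c(v)}=\nu(v)\text{ for each vertex $v$ of }\sigma\big\}.
\]
Note that $E_\sigma\subset E_\rho$ when $\rho$ is a face of $\sigma$, and that distinct simplices with the same colors give disjoint subspaces. Let $\widetilde W\subset P\times\mathbb{R}^I$ be the preimage of $W$, which is a cover of $W$, and set
\[
Z=\bigcup_{\sigma\in K}T(c(\sigma))\times E_\sigma\ \subset\ \widetilde W.
\]
A cube $q\times r$ lies in $Z$ if and only if $r\subset E_\sigma$ for some simplex $\sigma$ of $K$ with $c(\sigma)=\car(q)$, and this $\sigma$ is then unique.

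We first show that $Z$ is locally convex in $\widetilde W$. Let $q\times r$ be a cube of $\widetilde W$ with a corner $(x,p)\in Z$, all of whose edges at this corner lie in $Z$. If $q$ is a vertex, let $e=q$; otherwise, use ($\ast$) to choose an edge $e$ of $q$ at $x$ with $\car(e)=\car(q)$. Since $e\times\{p\}$ lies in $Z$, we have $p\in E_\sigma$ for some $\sigma$ with $c(\sigma)=\car(q)$. The coordinates indexed by $\car(q)$ are constant on $r$, by the definition of $W$. Hence $r\subset E_\sigma$, and $q\times r$ lies in $Z$. Thus $Z\rightarrow W$ is a local isometry.

It now suffices to show that $Z$ is homotopy equivalent to $T(K)$. By the uniqueness of $\sigma$ noted above, the projections
\[
T(c(\sigma))\times E_\sigma\longrightarrow T(c(\sigma))\cong T(\sigma)
\]
fit together to give a cellular map $h:Z\rightarrow T(K)$, and
\[
h^{-1}(T(\sigma))=\bigcup_{\emptyset\neq\rho\subset\sigma}T(c(\rho))\times E_\rho .
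\]
Fix $p\in E_\sigma$. Each $E_\rho$ in this union is convex and contains $p$, so the straight-line homotopy in the second factor is a deformation retraction of $h^{-1}(T(\sigma))$ onto $T(c(\sigma))\times\{p\}$. Hence $h$ restricts to a homotopy equivalence over each $T(\sigma)$. These subcomplexes cover $T(K)$, and each nonempty intersection of them is again of the same form. It follows that $h$ is a homotopy equivalence; see \cite[\S4.G]{Hatcher}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
By Lemma~\ref{universal}, the group $\pi_1(W)$ embeds in some $\mathsf{GL}_{N-1}(\mathbb{Z})$, and hence in $\mathsf{SL}_N(\mathbb{Z})$, where $N$ depends only on $d$. By \cite[Thm.~2C.5]{Hatcher}, the complex $X$ is homotopy equivalent to a simplicial complex of dimension at most $d$, which can be taken finite or countable if $X$ is so. Let $K$ be its barycentric subdivision, colored by assigning to the barycenter of a simplex the dimension of that simplex. Set $\Gamma=\pi_1(T(K))$. As in the proof of Theorem~\ref{rf}, the complex $T(K)$ is a model for $B\Gamma$ and admits an acyclic map to $X$. By Proposition~\ref{functor}, it has dimension at most $d$, and is compact and virtually special if $K$ is finite. This proves (\ref{linear-3}), while (\ref{linear-2}) follows from Proposition~\ref{embedding}.

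In general, $\Gamma$ is the directed union of the groups $\pi_1(T(L))$ over the finite connected subcomplexes $L\subset K$ containing a fixed vertex. By Proposition~\ref{embedding}, each of these groups has a faithful representation $\rho_L$ into $\mathsf{SL}_N(\mathbb{Z})$. Choose an ultrafilter on this directed set that contains $\{L:L\supset L_0\}$ for every $L_0$, and let $\mathsf{R}$ be the corresponding ultrapower of $\mathbb{Z}$, an integral domain of characteristic zero. The ultraproduct of the $\rho_L$ is then a faithful representation of $\Gamma$ into $\mathsf{SL}_N(\mathsf{R})$. This proves (\ref{linear-1}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{characterization}]
One implication is Theorem~\ref{linear}(\ref{linear-2}); note that a group with a finite-dimensional classifying space is torsion-free. Conversely, if $\Gamma<\mathsf{GL}_n(\mathbb{Z})$ is torsion-free, then the smooth manifold $\Gamma\backslash\mathsf{GL}_n(\mathbb{R})/\mathsf{O}(n)$ is a countable finite-dimensional model for $B\Gamma$. The target of an acyclic map from $B\Gamma$ is homotopy equivalent to the plus construction with respect to a perfect normal subgroup of $\Gamma$ \cite{HH}. Since $\Gamma$ is countable, the latter is obtained by attaching countably many cells of dimensions $2$ and $3$.
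\end{proof}

\begin{proof}[Proof of Corollary \ref{rips}]
Apply Theorem~\ref{rf} or Theorem~\ref{linear} to a classifying space $X$ for $Q$. The homotopy fiber of $B\Gamma\rightarrow X$ is acyclic, and in particular connected. By the long exact sequence of homotopy groups, the map $\Gamma\rightarrow Q$ is surjective, and the fiber is a classifying space for its kernel $\Lambda$.
\end{proof}

\begin{remark}
Each application of Lemma~\ref{completion} involves a cover of very large degree, so the value of $N(d)$ produced above is presumably far from optimal. We also do not know whether the dependence on $d$ is necessary in Theorem~\ref{linear}(\ref{linear-1}), where the ring is allowed to vary.
\end{remark}

\end{document}
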